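\documentclass[a4paper]{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\title{Metric SYZ conjecture uniformly in the K\"ahler class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Def}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
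\newcommand{\eps}{\epsilon}

\begin{document}
\maketitle

\begin{abstract}
We prove the metric SYZ conjecture for maximal Calabi-Yau degenerations with a threshold on the degeneration parameter that does not depend on the K\"ahler class, as the class ranges over a cone generated by finitely many semiample line bundles. The metric may thus collapse along a tower of holomorphic fibrations, at arbitrary rates, while the complex structure degenerates. For the standard anticanonical hypersurfaces of dimension at least three in any toric Fano manifold, this covers the whole K\"ahler cone.
\end{abstract}

\section{Introduction}

The metric form of the Strominger-Yau-Zaslow (SYZ) conjecture \cite{SYZ} is usually stated as follows.

\begin{conj}\label{conj}(\emph{cf.} \cite{LiNA}\cite{LiFano})
Let $X\to\mathbb{D}^*$ be a maximal degeneration of $d$-dimensional Calabi-Yau manifolds, with a polarization. For every $\delta>0$ there is $t_0>0$ such that, when $0<|t|<t_0$, the Ricci-flat metric on $X_t$ in the polarization class has a special Lagrangian torus fibration on an open set carrying at least the fraction $1-\delta$ of the volume.
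\end{conj}

Here degenerations are projective, they and their line bundles are meromorphic at $t=0$, and maximal means that the essential skeleton $Sk(X)$ has dimension $d$.

Y. Li proved the conjecture for the Fermat family \cite{LiFermat}, and reduced it in general to a property of the non-archimedean Monge-Amp\`ere equation \cite{LiNA}. Building on the variational method of Hultgren, Jonsson, Mazzon and McCleerey \cite{HJMM}, he treated in \cite{LiFano} the hypersurfaces
\begin{equation}\label{toric}
X_t=\{X_{can}+tF=0\}\subset X_\Delta
\end{equation}
in a toric Fano manifold. Here $X_{can}$ defines the toric boundary and $F$ is a generic anticanonical section. That result allows any fixed ample line bundle on $X_\Delta$, but assumes that no vertex of $\Delta$ is orthogonal to a vertex of the dual polytope. Further toric cases are in \cite{AH}. Conjecture \ref{conj} is now known in full: Li \cite{LiVal} deduced it from the existence of valuatively independent bases, which Blum and Liu \cite{BL} established.

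In these results the polarization is chosen first, and $t_0$ depends on it. The K\"ahler cone is not compact modulo scaling. Near a face on which the volume vanishes, the Ricci-flat metric undergoes a second collapse, along the fibres of a holomorphic fibration \cite{GW}\cite{Tos}\cite{GTZ}\cite{HT}. One would like a single neighbourhood of the large complex structure limit in which the SYZ fibration exists for all K\"ahler classes at once. Our result is

\begin{thm}\label{main}
Let $X\to\mathbb{D}^*$ be a maximal degeneration of Calabi-Yau manifolds, and let $L_1,\ldots,L_N$ be relatively semiample line bundles. For every $\delta>0$ there is $t_0>0$ with the following property. Whenever $0<|t|<t_0$, and
\[
\alpha=\sum a_\nu c_1(L_\nu),\qquad a_\nu\in\R_{\geq0},
\]
is any K\"ahler class on $X_t$ of this form, the Ricci-flat metric in $\alpha$ has a special Lagrangian torus fibration on an open set carrying at least the fraction $1-\delta$ of the volume.
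\end{thm}

\begin{cor}\label{toriccor}
For the family (\ref{toric}) in any toric Fano manifold, one $t_0$ serves all K\"ahler classes restricted from $X_\Delta$. If $d\geq3$, it serves all K\"ahler classes on $X_t$.
\end{cor}

Indeed, the nef cone of $X_\Delta$ is spanned by finitely many globally generated line bundles. For $d\geq 3$, restriction identifies it with the nef cone of $X_t$, and $H^2(X_\Delta,\R)$ with $H^2(X_t,\R)$, by Koll\'ar's appendix to \cite{Bor} and the Lefschetz theorem.

The case $N=1$ of Theorem \ref{main} is the theorem of Li and Blum-Liu, which we do not use. The new case is when the ratios of the $a_\nu$ are arbitrarily small compared with any function of $t$. The special Lagrangians can then be much longer than the diameter of the holomorphic fibres. At their scale the curvature need not be bounded, so the usual perturbation argument \cite{Zh}\cite{LiFermat} does not apply. Section \ref{generic} proves a uniform $C^0$ asymptotic for the metric, together with a finer asymptotic for its potential. Section \ref{application} shows that these two estimates suffice to construct the fibration.

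\begin{rmk}
Several ideas come from earlier work. Okounkov bodies and the contact sets of psh envelopes were brought to this problem in \cite{LiVal}. Approximating potentials by sections is due to Demailly \cite{Dem}, and was applied to degenerations in \cite{LiTheta}. Lemma \ref{skoda} is a crude fibrewise relative of \cite{LiSkoda}. Lemma \ref{harmonic} follows the transformation argument of Cheeger and Naber \cite{CN}, and almost calibrated sets are studied in \cite{ENV}. A different collapse with several scales is analysed in \cite{LT}.
\end{rmk}

\section{The metric on the generic region}\label{generic}

\subsection{Motivation: which scales are present?}

We study an arbitrary sequence $t_i\to0$, with K\"ahler classes $\alpha_i$ as in Theorem \ref{main}. We assume $d\geq2$, since elliptic curves are flat. The index $i$ is suppressed, and constants $C,c$ do not depend on it. Limits are taken along a fixed free ultrafilter, and `for large $i$' refers to this ultrafilter. A parameter chosen to tend to its limit `slowly' is chosen by a diagonal argument.

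Put $R=|\log|t||$, and let $K$ be the field of convergent Laurent series in $t$. After a base change there is a semistable model, and after taking multiples the $L_\nu$ are generated by sections over $K$. We give them Fubini-Study metrics, and we divide all curvature forms by $R$. Fix a very ample $L=L'+\sum L_\nu$, with $L'$ very ample and with the product metric. Its form $\theta_L$ dominates the forms of the $L_\nu$.

Rescaling $\alpha$ and grouping its coefficients by size, we write
\[
\alpha=\sum_{l=1}^k\eps_lH_l,\qquad \eps_1=1,\qquad \eps_{l+1}/\eps_l\to0.
\]
Each $H_l$ is a combination of a fixed set of the $L_\nu$, with coefficients having finite positive limits. Let $\theta_l$ be the corresponding form. The Ricci-flat metric in $\alpha/R$ is
\[
\omega=\theta+dd^c\varphi,\qquad\theta=\sum\eps_l\theta_l,\qquad\sup\varphi=0.
\]
We write $\mu$ for its normalized volume, and $\Delta_\omega=\tr_\omega dd^c$.

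The bundles occurring in $H_1,\ldots,H_l$ define a contraction $\pi_l:X\to Y_l$ with connected fibres. Thus $Y_k=X$, and $Y_0$ is a point. Put $p_l=\dim Y_l-\dim Y_{l-1}$. We allow $p_l=0$, and then there is nothing to prove at level $l$. A smooth fibre $Z$ of $\pi_l$ is Calabi-Yau, with a canonical probability measure $\mu_Z$.

We expect level $l$ to contribute $p_l$ real directions of size $\sqrt{\eps_l}$, and $p_l$ circles of length about $\sqrt{\eps_l}/R$. A circle of level $1$ can pass over an unbounded number of balls of radius $\sqrt{\eps_2}$. An estimate valid on most such balls is therefore of no use. We need one on \emph{every} fibre over a generic point of the base.

\subsection{Generic boxes}

We recall the volume asymptotics of \cite{BJ}. The top dimensional faces of $Sk(X)$ correspond to points of the central fibre with coordinates $z_0\cdots z_d=t$, at which the holomorphic volume form $\Omega$ is a unit times $d\log z_1\wedge\cdots\wedge d\log z_d$. Under the maps $R^{-1}\log|z|$, the measures $\mu$ converge to a probability measure $\mu_0$ on the union of these open faces. On each face it is a constant multiple of Lebesgue measure.

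Call a point of a face \emph{generic} if its $d$ coordinates and $1$ are linearly independent over $\Q$. Over some neighbourhood of such a point, Taylor expansion gives for any nonzero $g\in K(X)$
\begin{equation}\label{monomial}
g=c\,t^nz^m(1+O(|t|^\eta)),\qquad m\in\Z^d,\quad \eta>0.
\end{equation}
We call $m$ the exponent of $g$. The exponents of $K(Y_l)$ form a group of rank $\dim Y_l$, by Abhyankar's inequality for $K(Y_l)/K$ and $K(X)/K(Y_l)$. Choose $g_1,\ldots,g_d$ with independent exponents, such that for each $l$ the first $\dim Y_l$ of them lie in $K(Y_l)$. Put
\[
w=R^{-1}\log g=y+\sqrt{-1}\,\vartheta=(w_1,\ldots,w_k),\qquad w_l\in\C^{p_l}.
\]
For a small box $Q=Q_1\times\cdots\times Q_k$ around the point, $w$ identifies an open set $\cC\subset X_t$ with $Q\times\R^d/R^{-1}\Lambda$. Here $\Lambda$ is a fixed subgroup of finite index in $2\pi\Z^d$. On $\cC$ the form $\Omega$ is a constant multiple of $(1+o(1))dw$.

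By (\ref{monomial}) we may shrink $Q$ so that $U_l=\pi_l(\cC)$ avoids any given proper subvariety of $Y_l$. We arrange that $\pi_l$ is smooth over $U_l$ and that $w_{\leq l}$ are local coordinates there. Then $U_l$ is the quotient of the tube domain over $Q_{\leq l}$ by a lattice. Put $\cU_l=\pi_l^{-1}(U_l)$; this contains entire fibres. Applying (\ref{monomial}) to the generating sections, we may also assume that
\begin{equation}\label{negligible}
\theta_l=dd^c\tau_l\ \text{ on }\cU_l,\qquad \tau_l\in C^\infty(U_l),\qquad\|\tau_l\|_{C^2}=O(|t|^\eta).
\end{equation}
We call $Q$ a \emph{generic box}. Our claims are local and hold almost everywhere, so we shrink boxes freely.

Let $M_l$ be the Gram matrix of the forms $dw_{\leq l}$ with respect to $\omega$. On a fibre $Z$ of $\pi_l$, let $f_l$ be the density of the normalized volume of $\omega|_Z$ with respect to $\mu_Z$. Let $\nu_l$ be the density of $\pi_{l*}\mu$ on $U_l$, with respect to $dy_{\leq l}$ times Haar probability measure. The Monge-Amp\`ere equation and the Schur complement formula give
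\begin{equation}\label{det}
\det M_l=h_lf_l,\qquad h_l=c_l\,\frac{(\alpha^{\dim Z}\cdot Z)}{(\alpha^d)\,\nu_l},
\end{equation}
where $c_l$ depends only on the box. Note that $f_l$ has mean $1$ on each fibre, and $h_0=f_0=f_k=1$. Expanding the intersection numbers,
\begin{equation}\label{kappa}
h_{l-1}/h_l=(1+o(1))\,\eps_l^{p_l}\kappa_l.
\end{equation}
Here $\kappa_l$ is $\nu_l/\nu_{l-1}$, times the degree of $H_l$ on the fibres of $Y_l\to Y_{l-1}$, times a constant of the box. In particular $\kappa_l$ does not depend on the smaller terms of $\alpha$.

\subsection{Estimates on fibres}

\begin{lem}\label{measure}
(a) The densities $\nu_l$ converge locally uniformly to a positive continuous function of $y_{\leq l}$.

(b) For almost every $y'\in Q_{\leq l}$, the slice of $Sk(X)$ over $y'$ is covered, up to a null set for the conditional measure $\mu_{y'}$, by generic boxes having the same coordinates $w_{\leq l}$. For any sequence of fibres $Z$ over points with $y_{\leq l}\to y'$, the density of $\mu_Z$ on each box converges locally uniformly to that of $\mu_{y'}$.
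\end{lem}

\begin{proof}
Up to a constant, $\nu_l$ is the squared Hodge norm of the holomorphic section $\Omega/dw_{\leq l}$ of the Hodge bundle of $\pi_l$. The universal cover of $U_l$ contains balls of fixed radius, so the Schwarz lemma for period maps \cite{GS} gives $0\leq-dd^c\log\nu_l\leq C|dw|^2$. The region $\cC$ gives $\nu_l\geq c$, and $\nu_l$ has bounded mean. So $\log\nu_l$ is bounded in $C^1$. Its limit does not depend on $\vartheta$, since the periods tend to zero.

Apply (\ref{monomial}) to the $g_a$ at the other generic points of $Sk(X)$. Up to a null set, $\cU_l$ then corresponds to an open subset of $Sk(X)$ on which $y_{\leq l}$ is locally affine. By (a) this map is a submersion, so $w_{\leq l}$ can be completed to coordinates as above. On each such box the density of $\mu$ converges uniformly. Now (b) follows from (a) and Fubini's theorem.
\end{proof}

\begin{lem}\label{skoda}
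There are $k_0,C$ such that the following hold on every fibre $Z$ of $\pi_l$ over $U_l$, including $Z=X_t$.

(a) If $P$ is a line bundle with a semipositive singular metric $e^{-\chi}$ that is finite at $x$, there is a nonzero $s\in H^0(Z,P+k_0L)$ with
\[
\int_Z|s|^2e^{-2\chi}d\mu_Z\leq|t|^{-C}(|s|^2e^{-2\chi})(x).
\]
(b) Every $\theta_L$-psh function $\psi$ on $Z$ satisfies
\[
\int_Z(\sup\psi-\psi-C)_+\,d\mu_Z\leq C/R.
\]
\end{lem}

\begin{proof}
Call a quantity moderate if it is uniformly $O(|t|^{-C})$. The fibres give points of a quasi-projective subvariety $S$ of a Hilbert scheme, parametrizing smooth connected Calabi-Yau manifolds. By (\ref{monomial}), the inverse of their distance to the boundary of $S$ is moderate. By the \L ojasiewicz inequality \cite{BCR}, every continuous semialgebraic function on a space proper over $S$ is then moderate. So $Z$ is covered by a moderate number of coordinate balls of moderate inverse radius. The density of $\mu_Z$ with respect to Fubini-Study volume is moderate, and so is its inverse.

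Part (a) is now the construction of \cite{Dem}. Extend from $x$ to a coordinate ball by the Ohsawa-Takegoshi theorem, cut off, and solve $\bar\partial$ with a weight on $k_0L$ that is strictly positive and has a logarithmic pole at $x$. All losses are moderate and independent of $P,\chi$.

For (b), assume $\sup\psi=0$ and apply (a) to $R\psi$ at a maximum point. We get a section $s$ of $(k_0+1)L$ with $\sup|s|=1$ and with $\int|s|^2e^{-2R\psi}d\mu_Z$ moderate. The vanishing order of such sections is bounded by some $k_1$. By \L ojasiewicz again, the inverse norm of the $k_1$-jet of $s$ is moderate at every point. The van der Corput sublevel estimate shows that $\int|s|^{-a}d\mu_Z$ is moderate for some fixed $a>0$. H\"older's inequality now gives $\int e^{-a'R\psi}d\mu_Z\leq e^{CR}$ with a fixed $a'>0$, and (b) follows.
\end{proof}

Let $\psi$ be a sequence of $\theta$-psh functions on $X_t$ with bounded suprema. On a generic box they are psh up to the error (\ref{negligible}), and bounded in $L^1$ by Lemma \ref{skoda}. So they converge in $W^{1,1}_{loc}$ to a convex function $F(y)$, which we call the \emph{profile}. Hartogs' lemma gives $\psi\leq F+o(1)$ on $\cC$. On the fibres of $\pi_1$ the functions are $o(1)\theta_L$-psh, so $\sup_Z\psi-\psi\to0$ in $L^1(Z)$ uniformly. Hence $F$ depends only on $y_1$, and
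\begin{equation}\label{profile}
\psi\leq F+o(1)\ \text{ on }\cU_1,\qquad \psi\to F\ \text{ in }L^1(\cU_1).
\end{equation}
The same argument applies to $\eps_j^{-1}\varphi$ minus a constant, on any sequence of fibres of $\pi_{j-1}$. It gives a profile depending only on $y_j$.

We say that an asymptotic statement holds \emph{over} $y^0_{\leq j}$ if it holds at every sequence of points of $\cU_j$ with $y_{\leq j}\to y^0_{\leq j}$. Equivalently, it holds with any prescribed error over some neighbourhood, for large $i$. We identify Hermitian matrices with constant $(1,1)$-forms.

\begin{Def}\label{regular}
The point $y^0_{\leq j}$ is \emph{regular} if $y^0_{<j}$ is regular (a void condition for $j=1$), and there are a positive definite $p_j\times p_j$ matrix $\beta_j$ and a convex function $F_j$ on $Q_j$, differentiable at $y_j^0$, such that:
\begin{enumerate}
\item Over $y^0_{\leq j}$ we have $\omega\geq(1-o(1))\sum_{l\leq j}\eps_l\beta_l$ and $h_j\prod_{l\leq j}\det(\eps_l\beta_l)\to1$.
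\item On every sequence of fibres of $\pi_{j-1}$ over points with $y_{<j}\to y^0_{<j}$, the profile of $\eps_j^{-1}\varphi$ is $F_j$ up to an additive constant.
\end{enumerate}
\end{Def}

The first inequality is an upper bound for $M_j$. Since $\det M_j$ has fibre mean $h_j$, it forces $f_j\to1$ in $L^1$ on each of these fibres, and forces $M_j$ to be asymptotic to its upper bound in $L^1$ there. Our goal is to show that almost every point is regular.

\subsection{Slopes of potentials}

Write $H_{<l}=H_1+\cdots+H_{l-1}$, and similarly $H_{>l}$. Let $nH_{<l}+H_l$ have limit $\sum\lambda_\nu L_\nu$, with the sum taken over the bundles that occur. Let $\cS_{l,n}$ be the set of functions
\[
v=(mR)^{-1}\log|s|,\qquad 0\neq s\in H^0\Big(X_K,\sum m_\nu L_\nu\Big),\qquad 0\leq m_\nu<m\lambda_\nu.
\]
They are bounded above, and are $(n\sum_{a<l}\theta_a+\theta_l)$-psh for large $i$. Near a generic point each converges uniformly on $\cU_l$ to an affine function of $y_{\leq l}$. Let $\cO_l(y)$ be the closure of the set of $y_l$-components of their slopes, for all $n$. It is convex, since sections can be multiplied. It has nonempty interior, since their ratios generate $K(Y_l)$. The set $\cO_1(y)$ is an Okounkov body.

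\begin{lem}\label{slope}
Let $F$ be the profile of a sequence $\psi$ of $\theta$-psh functions with bounded suprema. If $F$ is differentiable at a generic point $y$, then $\nabla F(y)\in\cO_1(y)$.
\end{lem}

\begin{proof}
Fix $m$, and choose points $x\in\cC$ tending to $y$ with $\psi(x)\to F(y)$. For large $i$, the weight $mR\psi$ defines a semipositive metric on $\sum\lceil m\lambda_\nu\rceil L_\nu+L$. Lemma \ref{skoda}(a) and the mean value inequality give a section $s$ of $\sum\lceil m\lambda_\nu\rceil L_\nu+(k_0+1)L$ with
\[
R^{-1}\log|s|(x)=m\psi(x),\qquad R^{-1}\log|s|\leq mF+C+o(1)\ \text{ on }\cC .
\]
Here and below $C$ and the box do not depend on $m$. By Lemma \ref{skoda}(b) on the fibres of $\pi_1$, the upper bound extends to $\cU_1$ with a larger $C$.

Expand $s$ in a fixed rational frame of $\pi_{1*}((k_0+1)L)$, and clear a fixed denominator. The coefficients are sections of $\sum(\lceil m\lambda_\nu\rceil+k_1)L_\nu$, with $k_1$ fixed. Over $U_1$, the largest of their norms is comparable with $\sup_Z|s|$ up to a moderate factor, by the \L ojasiewicz inequality as above. So for one coefficient $g$, the profile $G$ of $R^{-1}\log|g|$ satisfies
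\[
G\leq mF+C\ \text{ on the box},\qquad G(y)\geq mF(y)-C .
\]

Gaussian elimination gives a $K$-basis of this space of sections with distinct exponents at $y$. The elimination terminates, since otherwise a nonzero formal section would have zero Taylor expansion. By orthogonality of characters, $G$ is near $y$ a maximum of affine functions whose slopes are slopes of basis elements. One such slope $\xi$ is a subgradient of $G$ at $y$. Since $G$ is convex on the whole box,
\[
F(\tilde y)\geq F(y)+\langle\xi/m,\tilde y-y\rangle-2C/m
\]
for all $\tilde y$ in the box. Hence $\xi/m\to\nabla F(y)$ as $m\to\infty$. Finally $\xi/(m+C')\in\cO_1(y)$ for a fixed integer $C'$.
\end{proof}

\begin{lem}\label{interior}
Let $F$ be the profile of $\varphi$, and let $v\in\cS_{1,1}$ have constant slope $\xi$ on $Q$. For $\sigma>0$,
\[
\nabla F+\sigma(\nabla F-\xi)\in\cO_1(y)
\]
outside a subset of $Q$ of $\mu_0$-measure at most $d\sigma$. In particular $\nabla F(y)$ lies in the interior of $\cO_1(y)$ almost everywhere.
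\end{lem}

\begin{proof}
Let $u$ be the largest $\omega$-psh function below $g=\sigma(\varphi-v)$. The obstacle is smooth away from a divisor, along which it tends to $+\infty$. So it can be replaced by a smooth function without changing the envelope or the contact set. The Monge-Amp\`ere measure of the envelope of a smooth function is $(\omega+dd^cg)^d$ restricted to the contact set, where $\omega+dd^cg\geq0$ \cite{Ber}. As $\omega+dd^cg\leq(1+\sigma)\omega$, the contact set has measure at least $(1+\sigma)^{-d}\geq1-d\sigma$.

Thus $\varphi+u$ is $\theta$-psh and equals $(1+\sigma)\varphi-\sigma v$ outside measure $d\sigma$. Its supremum is bounded, by Lemma \ref{skoda}(b). Its profile agrees with that of $(1+\sigma)\varphi-\sigma v$ outside measure $d\sigma$, and so do the gradients. Apply Lemma \ref{slope}. For the last claim, choose $\xi$ in the interior of the convex hull of finitely many slopes that are constant on a small box, and let $\sigma\to0$.
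\end{proof}

\subsection{Geodesic balls}\label{balls}

Fix $j$ and a regular point $y'=y^0_{<j}$. Here and in section \ref{structure} we divide $\omega$, $\varphi$ and all the $\eps_l$ by $\eps_j$, so that $\eps_j=1$. Choose any sequence of points of $U_{j-1}$ with $y_{<j}\to y'$. On the universal cover, take affine coordinates $W$ centred at these points in which $\omega'=\sum_{l<j}\eps_l\beta_l$ is Euclidean. Let $\cV$ be the pullback of $X_t$ to the ball $\{|W|<2\}$, with normalized volume $\mu$. On all of $\cV$ we have $y_{<j}\to y'$ and $\omega\geq(1-o(1))\omega'$. For $j=1$ we take $\cV=X_t$.

The map $W$ is proper and uniformly Lipschitz, so geodesic balls of a fixed small radius about points with $|W|<1$ are relatively compact. On them we have the standard consequences of $\mathrm{Ric}\geq0$ \cite{PLi}: volume doubling, the $L^1$ Poincar\'e inequality, the mean value and weak Harnack inequalities, and the Cheng-Yau gradient estimate. The maximal operator $\mathcal M$ over such balls is of weak type $(1,1)$.

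Let $\cU\subset\cV$ be a component of the preimage of $\cU_j$, and $\cC'\subset\cU$ a component of the preimage of $\cC$. The map
\[
x=(W,y_j):\cU\to\R^e,\qquad e=2\dim Y_{j-1}+p_j,
\]
is harmonic, and preimages of small closed balls are compact and connected. By Lemma \ref{measure}, $x_*\mu$ has bounded density. Let $M$ be the Gram matrix of $(dW,dw_j)$. By (\ref{det}) and (\ref{kappa}), the fibre mean of $\det M$ converges to a positive continuous function $h(y_j)$. Let $\tr_E$ be the Euclidean trace in the coordinates $(W,w_{\geq j})$. We make two hypotheses on the region $|W|<1$.

\begin{description}
\item[(H1)] The integrals $\int_{\cU}|\nabla y_j|^2d\mu$ and $\int_{\cC'}\tr_E\omega\,d\mu$ are bounded. The part of the latter in the directions $w_{>j}$ tends to zero.
\item[(H2)] There are a function $\psi$ on $\cV$ and a convex function $F(y_j)$ such that $dd^c\psi\leq\omega-\theta_j$ and $(-\psi-C)_+\to0$ in $L^1(\cV)$. On $\cU$ we have $\psi\leq F+o(1)$, and $\psi\to F$ in $L^1$.
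\end{description}

Given $x^0=(W^0,y_j^0)$ with $|W^0|<1/2$, put $\rho=\min(|y_j-y_j^0|,\eta)$ on $\cU$ and $\rho=\eta$ elsewhere. Let $\cC_r$ be the part of $\cC'$ over the cube of radius $r$ about $x^0$. We call $x^0$ \emph{anchored} if there are $\eta,A$ such that, for each small $r$ and large $i$,
\begin{itemize}
\item $\mathcal M|\nabla\rho|\leq A$ on at least half of $\cC_r$, and
\item the mean of $(\tr_E\omega)^{1/2}$ on $\cC_r$ is at most $A$.
\end{itemize}
This persists when $\eta$ decreases. Under (H1) almost every point is anchored. To see this, bound $|\nabla\rho|$ by $1_{\cU}|\nabla y_j|$, use the weak type inequality, and apply the differentiation theorem to the limits of the measures pushed forward by $x$.

\begin{prop}\label{ball}
Assume (H1) and (H2). Let $x^0$ be anchored, with $(y',y_j^0)$ generic. Suppose that $F$ is differentiable at $y_j^0$, with gradient in the interior of $\cO_j(y',y_j^0)$. Then there is a positive definite $\bar M$ with $\det\bar M=h(y_j^0)$ such that
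\[
M\leq(1+o(1))\bar M,\qquad\psi\to F(y_j^0)
\]
at every sequence of points of $\cU$ with $x\to x^0$.
\end{prop}

\begin{proof}
\emph{Step 1: a centre.} Join pairs of points by a straight segment in $x$ followed by one in the remaining coordinates, and average. By (H1) and anchoring, the mean distance between $\cC_r$ and $\cC_{2r}$ is at most $Cr+o(1)$, and likewise within $\cC_r$. Sum over dyadic scales, and let the smallest scale tend to zero slowly. We obtain points $p$ with
\begin{equation}\label{centre}
x(p)\to x^0,\qquad\mathcal M|\nabla\rho|(p)\leq A,\qquad\mu(B(p,s))\geq cs^e
\end{equation}
for every small fixed $s$.

\emph{Step 2: the ball stays in $\cU$.} Choose finitely many $v_a\in\cS_{j,n}$ whose $y_j$-slopes contain $\nabla F(y_j^0)$ in the interior of their convex hull. Subtract constants so that they tend to zero at $(y',y_j^0)$, and put
\[
u=\max_av_a-\psi+F(y_j^0).
\]
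By (H2) and (\ref{negligible}), $\Delta_\omega u\geq-C$ on $\cV$. For small $\eta$, differentiability of $F$ and (H2) give
\[
u\geq c\rho-o(1)\ \text{ on }\{\rho<\eta\},\qquad (u-C\rho)_+\to0\ \text{ in }L^1(\cV).
\]
By (\ref{centre}) and the Poincar\'e inequality, $\rho$ has mean at most $Cs+o(1)$ on $B(p,2s)$. The mean value inequality then gives
\begin{equation}\label{ubound}
u\leq Cs+o(1)\quad\text{on }B(p,s).
\end{equation}
So at each point of this ball, either $\rho=\eta$ or $\rho\leq Cs+o(1)$. The ball is connected, so for small $s$ the second alternative holds throughout. Thus some fixed ball $B(p,2s_0)$ lies in $\cU$. The gradient estimate gives $M\leq C$ on $B(p,s_0)$.

\emph{Step 3: the Gram matrix is almost constant.} For each constant covector $\xi$, the function $M(\xi,\xi)$ is the squared norm of a holomorphic $1$-form, so it is subharmonic. Put
\[
\bar M(\xi,\xi)=\lim_{s\to0}\lim_i\sup_{B(p,s)}M(\xi,\xi).
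\]
Apply the weak Harnack inequality to $\sup_{B(p,2s)}M(\xi,\xi)-M(\xi,\xi)$. It shows that the mean of $|M(\xi,\xi)-\bar M(\xi,\xi)|$ on $B(p,s)$ tends to zero, as $i\to\infty$ and then $s\to0$. In particular $\bar M$ is a Hermitian form. The resulting Gram matrix of the real functions $x$ is nondegenerate. Otherwise $x$ would map $B(p,s)$ into a set of volume $o(s^e)$, contrary to (\ref{centre}).

\emph{Step 4: entire fibres lie in the ball.} Let $s=s_i\to0$ slowly. Rescale distances and $x-x(p)$ by $s^{-1}$, and the measure by $s^{-e}$. The components of $x$ are harmonic, with bounded gradients and asymptotically constant nondegenerate Gram matrix on every bounded ball. By the Cheeger-Colding splitting theorem (\cite{CC}, \cite[Lemma 1.21]{CN}), any pointed measured limit is a product $\R^e\times Z'$. Its measure is Lebesgue measure times a measure $\nu'$, and $x$ is a linear isomorphism on the first factor.

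Since $x_*\mu$ has bounded density, $\nu'$ is finite. If $z\in Z'$ is at large distance $D$ from the base point, the ball of radius $D/2$ about $(0,z)$ therefore has measure $o(D^e)$. By doubling it has measure at least $cD^e$. So $Z'$ is bounded.

It follows that for some $D$ and large $i$, the sphere $\partial B(p,Ds)$ does not meet $\{|x-x^0|\leq s\}$. The latter set is connected and contains $p$, so it lies in $B(p,Ds)$. The two sets have comparable measure. Averaging $\det M$ over the smaller one gives $\det\bar M=h(y_j^0)>0$. As $s$ may tend to zero arbitrarily slowly, every sequence with $x\to x^0$ has distance $o(1)$ from $p$. The bound on $M$ now follows from the definition of $\bar M$. The lower bound on $\psi$ follows from (\ref{ubound}), and the upper bound from (H2).
\end{proof}

\begin{cor}\label{top}
Almost every $y_1^0$ is regular, and $\varphi\to F_1(y_1^0)$ over $y_1^0$. The matrix $\beta_1$ is continuous on the set of these points. Moreover $M_1\to\beta_1^{-1}$ and $f_1\to1$ in measure.
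\end{cor}

\begin{proof}
Take $j=1$ and $\psi=\varphi$. Then (H2) follows from Lemma \ref{skoda} and (\ref{profile}). Choose $v_a\in\cS_{1,1}$ whose slopes span affinely. The current $\theta+dd^c\log\sum e^{v_a}$ is positive and cohomologous to $\omega$, and it dominates $c|dw_1|^2$ on $\cU_1$ over a small box. Its trace has mean $d$, which bounds $\int|\nabla y_1|^2d\mu$. The rest of (H1) follows by integrating $dd^c\varphi$ against a cutoff, since $\varphi\to F(y_1)$ in $L^1$.

Now apply Lemma \ref{interior} and Proposition \ref{ball}, with $\beta_1=\bar M^{-1}$. The last claims follow from the upper bound on $M_1$ and the fibre mean of its determinant.
\end{proof}

\subsection{Reference metrics}

Corollary \ref{top} holds for every sequence of classes. We apply it to auxiliary classes for which $\pi_l$ is the \emph{first} contraction. For $n\geq1$, let $\omega^{l,n}$ be the Ricci-flat metric in the class
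\[
R^{-1}\big(nH_{<l}+H_l+R^{-1}\eps_kH_{>l}\big),
\]
with $\eps_k$ in its original normalization. Let $\varphi^{l,n}$ be its potential, with supremum zero, and $\Phi^{l,n}(y_{\leq l})$ its profile. For almost every $y$ we obtain a positive definite form $B^{l,n}(y)$ in the variables $w_{\leq l}$ such that
\begin{equation}\label{reference}
\omega^{l,n}\geq(1-o(1))B^{l,n}(y),\qquad\varphi^{l,n}\to\Phi^{l,n}(y)\qquad\text{over }y_{\leq l}.
\end{equation}
These statements hold on every fibre over the point in question, which is the purpose of the construction. Let $\beta^{l,n}$ be the $w_l$-block of $B^{l,n}$.

\begin{lem}\label{refdet}
Along a subsequence of $n$, we have $\det\beta^{l,n}/\kappa_l\to1$ almost everywhere, for each $l$.
\end{lem}

\begin{proof}
For the metric $\omega^{l,n}$, the matrix $M_l$ converges in measure to $(B^{l,n})^{-1}$, and $f_l\to1$. By Jacobi's identity for complementary minors, $\det\beta^{l,n}$ is the limit of $\det M_{l-1}/\det M_l$. By (\ref{det}) and (\ref{kappa}), the ratio in the lemma is thus the limit in measure of the function $f_{l-1}$ of $\omega^{l,n}$.

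For $l=1$ this is $1$. For $l>1$, let $n\to\infty$ with $i$. Then $n^{-1}\omega^{l,n}$ is a sequence whose first contraction is $\pi_{l-1}$, so $f_{l-1}\to1$ in measure by Corollary \ref{top}. This holds however slowly $n$ grows. So the ratio tends to $1$ in measure as $n\to\infty$, and almost everywhere along a subsequence.
\end{proof}

We keep to this subsequence. Fix $v\in\cS_{l,1}$ whose slope is constant on $Q$ and has $y_l$-component $\xi$ in the interior of $\cO_l$ throughout $Q$. Apply Lemma \ref{interior} to each $\omega^{l,n}$ with this same $v$, and use Fatou's lemma. For almost every $y$ there is $\sigma>0$ such that
\begin{equation}\label{refslope}
\partial_{y_l}\Phi^{l,n}+\sigma(\partial_{y_l}\Phi^{l,n}-\xi)\in\cO_l(y)\quad\text{for infinitely many }n.
\end{equation}

\subsection{Structure theorem for the metric}\label{structure}

\begin{thm}\label{structurethm}
Let $1\leq j\leq k$. There is a null set in $Q_{<j}$ such that, for every regular $y'$ outside it, $(y',y_j)$ is regular for almost every $y_j$.
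\end{thm}

\begin{proof}
The case $j=1$ is Corollary \ref{top}, so let $j>1$. We require that Lemma \ref{measure}(b) holds at $y'$. We also require that almost every point of the slice over $y'$ is generic and satisfies (\ref{reference}), Lemma \ref{refdet} and, within $Q$, (\ref{refslope}). This excludes a null set. We use the notation of section \ref{balls}. We write $o_n(1)$ for a quantity whose limit in $i$ tends to zero as $n\to\infty$.

For fixed $n$, choose weights $\eps_l'=(1+o(1))\eps_l$ so that
\[
\tilde\omega=\sum_{l\geq j}\eps_l'\,\omega^{l,n}
\]
has the same coefficient of $H_l$ as $\omega$, for each $l\geq j$. The linear system for $\eps_l'/\eps_l$ has matrix $I+o(1)$, so this is possible. Put $\tilde\varphi=\sum\eps_l'\varphi^{l,n}$. By (\ref{negligible}), the forms $\omega-\tilde\omega$ and $dd^c(\varphi-\tilde\varphi)$ differ on $\cV$ by a form pulled back from the base, of size $o(1)$ relative to $\omega'$.

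Cover most of the slice by finitely many small boxes on which (\ref{reference}) holds with a small error, and freeze the $\beta^{l,n}$ on each. The off-diagonal blocks of $B^{l,n}$ are absorbed because $\eps_l/\eps_{l-1}\to0$. So outside a subset of measure $o_n(1)$ in each fibre $Z$ of $W$,
\begin{equation}\label{compare}
\omega'+\tilde\omega\geq(1-o_n(1))\,\omega_n,\qquad\omega_n:=\omega'+\sum_{l\geq j}\eps_l\beta^{l,n},\qquad\frac{\omega_n^d}{\omega^d}=1+o_n(1).
\end{equation}
The last relation holds by Lemma \ref{refdet}, since the determinants (\ref{kappa}) telescope to $\det\omega=1/h_k$.

\emph{Step 1: all fibres have the same profile.} Take any sequence of fibres $Z$, of dimension $q$. On $Z$ the forms $\omega$ and $\tilde\omega$ are cohomologous, so $\tr_{\omega|_Z}\tilde\omega$ has mean $q$ with respect to $f_{j-1}\mu_Z$. Regularity of $y'$ gives $f_{j-1}\to1$ in $L^1(Z)$. By (\ref{compare}) and the arithmetic-geometric mean inequality, the trace is at least $q-o_n(1)$ outside measure $o_n(1)$. It is nonnegative everywhere, so $|q-\tr_{\omega|_Z}\tilde\omega|$ has mean $o_n(1)$.

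Let $G$ be $(\varphi-\tilde\varphi)|_Z$ minus its mean. By Lemma \ref{skoda} it is bounded in $L^1$, independently of $n$. Integration by parts on $Z$ gives
\[
\int_Z\frac{|\nabla G|^2}{1+G^2}\,f_{j-1}d\mu_Z=-C\int_Z\arctan(G)\,(q-\tr_{\omega|_Z}\tilde\omega)\,f_{j-1}d\mu_Z=o_n(1).
\]
The Euclidean trace of $\omega|_Z$ has bounded mean on $\cC$, since its potential is bounded in $L^1$. Hence $\partial_{y_j}G=o_n(1)$ in measure there.

By (\ref{reference}), the profile of $\tilde\varphi|_Z$ is $\Phi^{j,n}(y',\cdot)$. So if $F_j$ is the profile of $\varphi|_Z$, then
\[
\partial_{y_j}\Phi^{j,n}(y',\cdot)\to\nabla F_j\quad\text{in measure, as }n\to\infty.
\]
The left side does not depend on the sequence of fibres. This proves item 2 of Definition \ref{regular}. By convexity the convergence holds wherever $F_j$ is differentiable. So (\ref{refslope}) shows that $\nabla F_j$ is in the interior of $\cO_j$ almost everywhere.

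\emph{Step 2: convergence in measure on $\cV$.} Along a holomorphic section $\{w_{\geq j}=\mathrm{const}\}$ of a generic box, (\ref{negligible}) gives $dd^c\varphi\geq(1-o(1))\omega'$. Any average $b(W)$ of $\varphi$ over such sections therefore satisfies
\begin{equation}\label{b}
dd^cb\geq(1-o(1))\omega'.
\end{equation}
We average with the weights $\mu_{y'}$ over finitely many boxes that slowly exhaust the slice. By Lemmas \ref{measure} and \ref{skoda}, the fibre mean of $\varphi-b$ then tends to zero uniformly, and $\varphi-b$ is uniformly integrable. By (\ref{reference}) and Lemma \ref{skoda}, $\tilde\varphi$ is also uniformly integrable, and its fibre mean tends uniformly to a constant.

Let $\chi(W)\geq0$ be a cutoff equal to $1$ on the unit ball. Then
\begin{equation}\label{identity}
\int\chi\,(d-\tr_\omega\tilde\omega)\,d\mu=\int\chi\,\Delta_\omega b\,d\mu+\int(\varphi-b-\tilde\varphi)\,\Delta_\omega\chi\,d\mu+o(1).
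\end{equation}
The Gram matrix of $dW$ is bounded, and tends to the identity in $L^1$ on every fibre. The pushforward of $\mu$ by $W$ has asymptotically constant density. So the last integral tends to zero. By (\ref{b}) we conclude that
\begin{equation}\label{trace}
\int\chi\,\tr_\omega(\omega'+\tilde\omega)\,d\mu\leq(d+o(1))\int\chi\,d\mu .
\end{equation}
Combine this with (\ref{compare}) and the equality case of the arithmetic-geometric mean inequality. All eigenvalues of $\omega_n$ relative to $\omega$ are $1+o_n(1)$, outside a subset of $\{|W|<1\}$ of measure $o_n(1)$.

It follows that the $\beta^{j,n}(y',\cdot)$ converge in measure, as $n\to\infty$, to a positive definite $\beta_j(y_j)$ with determinant $\kappa_j$. This limit does not depend on the centres of the balls. In measure,
\begin{equation}\label{inmeasure}
M\to(I\oplus\beta_j)^{-1}\ \text{ on }\cU,\qquad\tr_E\omega\to\tr(I\oplus\beta_j)\ \text{ on }\cC'.
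\end{equation}

\emph{Step 3: the hypotheses hold.} Let $b_1$ be the average of $\varphi$ over the sections of $\cC'$ alone, and put $\psi=\varphi-b_1$. This normalization fixes the additive constant in the profile, so Step 1 gives $\psi\to F_j$ on all fibres. Then (H2) follows from (\ref{b}), Lemma \ref{skoda} and the fibrewise form of (\ref{profile}).

Near almost any $y_j$, and for a fixed $n$, (\ref{reference}) gives $\tilde\omega\geq c|dw_j|^2$. So (\ref{trace}) bounds $\int|\nabla y_j|^2d\mu$ there. Identity (\ref{identity}) bounds $\int\chi\Delta_\omega b\,d\mu$, and hence the Euclidean mass of $dd^cb$. As $\varphi-b$ is bounded in $L^1$, the mean of $\tr_E\omega$ on $\cC'$ is bounded. Its part in the directions $w_{>j}$ tends to zero, because $\psi\to F_j(y_j)$. Thus (H1) holds near almost every $y_j$.

\emph{Step 4: from most centres to all centres.} Apply Proposition \ref{ball} to one sequence of centres, at almost every $x^0$. By (\ref{inmeasure}), $\beta_j^{-1}$ is essentially bounded near almost every $y_j$. So is $\beta_j$, since its determinant is $\kappa_j$.

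Fix such a point $y_j^0$. Assume also that it is generic, that (H1) holds near it, that $\beta_j$ is approximately continuous there, and that $F_j$ has a gradient there in the interior of $\cO_j$. These conditions do not involve the centres. Now take \emph{any} sequence of centres. By (H1) and (\ref{inmeasure}), both $|\nabla y_j|$ and $(\tr_E\omega)^{1/2}$ converge in $L^1$ near $y_j^0$ to bounded functions. The weak type inequality shows that $(0,y_j^0)$ is anchored.

Proposition \ref{ball} applies. By (\ref{inmeasure}) its matrix satisfies $\bar M\geq(I\oplus\beta_j(y_j^0))^{-1}$, and the determinants agree, so equality holds. Given any sequence of points over $(y',y_j^0)$, we use their images as centres. This proves item 1 of Definition \ref{regular}.
\end{proof}

\subsection{Some examples}

\begin{eg}
For the hypersurface of bidegree $(2,4)$ in $\mathbb P^1\times\mathbb P^3$, the K\"ahler cone consists of the multiples of $h_1+\eps h_2$ with $0<\eps<\infty$, where $h_1,h_2$ are the hyperplane classes. As $\eps\to0$ the threefold collapses along a K3 fibration. Corollary \ref{toriccor} gives, for one fixed small $t$, special Lagrangian fibrations on most of the volume for every $\eps$.
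\end{eg}

\begin{eg}
For tridegree $(2,2,3)$ in $\mathbb P^1\times\mathbb P^1\times\mathbb P^2$, the classes $h_1+\eps h_2+\eps'h_3$ with $\eps'\ll\eps\ll1$ give a tower $X\to\mathbb P^1\times\mathbb P^1\to\mathbb P^1$. The three circles of the torus fibre then have three different scales.
\end{eg}

\subsection{Open questions}

\begin{enumerate}
\item We do not prove uniformity over the whole K\"ahler cone of an arbitrary maximal degeneration. Our tower exists because the cone is spanned by finitely many semiample classes. Can this assumption be removed, for instance when the classes approach an irrational boundary ray?
\item The proof gives no value for $t_0$. How fast does the uncovered volume decay as $t\to 0$, uniformly in the class?
\end{enumerate}

\section{Application to the SYZ conjecture}\label{application}

\subsection{Periods of the symplectic form}

We return to the normalization $\eps_1=1$. Fix a regular point $y^0=y^0_{\leq k}$ of a generic box, and put $\omega_0=\sum\eps_l\beta_l$. Since $\det\omega=1/h_k$, the lower bound in Definition \ref{regular} improves to
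\begin{equation}\label{C0}
|\omega-\omega_0|_{\omega_0}\to0\quad\text{over }y^0.
\end{equation}
On $\cC$ we have $\omega=dd^c\phi$, with $\phi=\varphi+\sum\eps_l\tau_l$.

Choose a basis of $\Lambda$ in which $p_l$ vectors have \emph{level} $l$, meaning that their first nonzero block is the $l$-th. For such a vector $\gamma$ and $q\in\cC$, let $\gamma_q$ be the straight circle through $q$ in this direction. It lies in a fibre of $\pi_{l-1}$, and its $\omega_0$-length is comparable to $\sqrt{\eps_l}/R$. Integrating the exact form $\omega$ over the $2$-tori spanned by two vectors of level $l$ shows that $\beta_l$ is real. So $\omega_0$ has a primitive $\lambda_0$ which is a constant multiple of $\sum\eps_l\langle\beta_l(y_l-y_l^0),d\vartheta_l\rangle$.

\begin{lem}\label{period}
There is a primitive $\lambda$ of $\omega$ with the following property. Let $\delta>0$. For all sufficiently small $r_k$, then all sufficiently small $r_{k-1}$, and so on down to $r_1$, and then for large $i$, we have on $\cB=\{|y_l-y_l^0|_\infty<r_l\text{ for all }l\}$
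\begin{equation}\label{two}
|\omega-\omega_0|_{\omega_0}\leq\delta,\qquad\Big|\int_{\gamma_q}(\lambda-\lambda_0)\Big|\leq\delta\,\frac{\eps_lr_l}{R}\quad\text{for $\gamma$ of level }l.
\end{equation}
\end{lem}

\begin{proof}
Let $y(q)\to y^0$. On the fibre of $\pi_{l-1}$ through $q$, the functions $\eps_l^{-1}\phi$ converge modulo constants to $F_l$. By (\ref{C0}) they have bounded Laplacian near $y^0$, so the convergence is in $C^1$. Hence $R\eps_l^{-1}\int_{\gamma_q}d^c\phi$ has a limit that does not depend on the sequence $q$. Subtract a constant combination of the $d\vartheta$ from $d^c\phi$ to make all these limits zero. This defines $\lambda$.

Take $r_k$ so small that $|\omega-\omega_0|\leq\delta'$ on the cube of radius $r_k$ about $y^0$, where $\delta'\ll\delta$. Given $q\in\cB$, let $q^*$ be obtained by replacing $y_{\geq l}$ with $y^0_{\geq l}$. By Stokes' theorem, the periods of $\lambda-\lambda_0$ on $\gamma_q$ and $\gamma_{q^*}$ differ by at most
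\[
C\delta'R^{-1}\sqrt{\eps_l}\sum_{a\geq l}\sqrt{\eps_a}\,r_a\leq C\delta'\eps_lr_l/R .
\]
On $\gamma_{q^*}$ the period of $\lambda_0$ vanishes. That of $\lambda$ is at most $\delta'\eps_lr_l/R$, once $r_1,\ldots,r_{l-1}$ are small in terms of $r_l$.
\end{proof}

\subsection{Almost calibrated submanifolds}

Since (\ref{two}) controls no derivative of the metric, we use estimates that are invariant under scaling. Let $\Omega_0$ be a standard holomorphic volume form on $\C^d$. Call a properly embedded oriented $d$-manifold $S\subset\C^d$ without boundary \emph{$\delta$-calibrated} if $\operatorname{Re}\Omega_0|_S\geq(1-\delta)\vol_S$, and if the volume ratio $\vol(S\cap B_r)/\vol(B_r^d)$ has upper limit at most $1+\delta$ as $r\to\infty$. This notion is invariant under translations and dilations.

\begin{lem}\label{flat}
Let $S_m$ be $\delta_m$-calibrated, with $\delta_m\to0$. Then the $S_m$ satisfy a uniform Sobolev inequality, and the volume ratios of all balls centred on $S_m$ are at most $1+o(1)$. If $0\in S_m$, a subsequence converges to a plane of multiplicity one, as currents, as varifolds and locally in Hausdorff distance.
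\end{lem}

\begin{proof}
For a compact domain $E\subset S_m$, fill $\partial E$ using the Federer-Fleming isoperimetric inequality, and integrate the closed form $\operatorname{Re}\Omega_0$. This gives $\vol E\leq C\vol(\partial E)^{d/(d-1)}$. The Sobolev inequality and a lower bound on volume ratios follow. Under a local mass bound, a subsequence thus converges to an integral cycle, with convergence of supports. Since mass is asymptotic to the integral of $\operatorname{Re}\Omega_0$, the masses converge and the limit is calibrated, hence minimizing.

Fix a small $\eta>0$. By Allard's theorem \cite{Sim}, a minimizing cycle through the origin with volume ratio at most $1+\eta$ in $B_1$ is smooth near the origin, with uniform estimates. So it has ratio at most $1+\eta/2$ in $B_\sigma$, for some $\sigma=\sigma(\eta)$. By compactness, for large $m$ the bound $1+\eta$ on any ball centred on $S_m$ passes from radius $r$ to radius $\sigma r$. It holds for all large radii, and therefore for all radii. As $\eta$ is arbitrary, any limit has all volume ratios at most $1$, and is a plane of multiplicity one.
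\end{proof}

\begin{lem}\label{harmonic}
The following holds for small $\delta$, depending only on $d$. Let $S$ be $\delta$-calibrated, and let $v:S\to\R^d$ be a smooth solution of $\operatorname{div}(a\nabla v)=0$, where $|a-I|\leq\delta$. Suppose that for some linear $A:\R^d\to\C^d$, the difference between $Av$ and the position vector $\zeta$ is bounded on $S$. Then $dv$ is invertible everywhere.
\end{lem}

\begin{proof}
Fix a point of $S$ as origin. We claim that for suitable $\sigma,\eta$, and small $\delta$, the estimate
\begin{equation}\label{excess}
r^{-d-2}\int_{S\cap B_r}|A_rv-\zeta|^2\leq\eta^2
\end{equation}
for an affine map $A_r:\R^d\to\C^d$ implies the same estimate at radius $\sigma r$. Moreover the linear parts satisfy $\|A_{\sigma r}\|\leq(1+C\eta)\|A_r\|$.

Rescale to $r=1$, and consider a sequence of counterexamples with $\delta\to0$. By Lemma \ref{flat} they converge to a plane $P$. The maps $u=A_1v$ solve the same equation. So they are bounded in $L^\infty\cap W^{1,2}$ on $S\cap B_{3/4}$, by Moser iteration and the Caccioppoli inequality. Push the currents $u[S]$ forward by the orthogonal projection $\Pi$ to $P$. This gives functions bounded in $BV$, which subconverge in $L^1$ to some $u_\infty$. The projection has degree one and the masses converge, so it is one-to-one outside a set of vanishing measure. Hence $u-u_\infty\circ\Pi\to0$ in measure on $S$.

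Test the equation against $\chi\circ\Pi$. As the tilt of $S$ tends to zero in $L^2$, we get $\int_Sdu\wedge\Pi^*(*d\chi)\to0$. By Stokes' theorem $u_\infty$ is harmonic. It is $\eta$-close to the inclusion of $P$ in $L^2$, and takes values in an affine $d$-plane. Its affine Taylor approximation at $0$ is thus $C\eta$-close to the inclusion, with error at most $C\eta\sigma^2$ on $B_\sigma$. Compose $A_1$ with the projection to that $d$-plane and the inverse of this approximation. If $C\sigma<1/2$, the result satisfies (\ref{excess}) at radius $\sigma$ far along the sequence. This proves the claim.

By hypothesis (\ref{excess}) holds at large radii. Take $\eta$ small in terms of $\sigma$, and iterate. We obtain (\ref{excess}) along a sequence $r\to0$, with $\|A_r\|=O(r^{-1/2})$. If $dv(0)$ had rank less than $d$, then on $S\cap B_r$ the map $A_rv$ would be within $O(r^{3/2})$ of an affine subspace of dimension less than $d$. This contradicts (\ref{excess}).
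\end{proof}

\subsection{The fibration}

\begin{prop}\label{fibration}
Suppose (\ref{two}) holds on $\cB$, with $\delta$ small depending on $y^0$. For large $i$, there is a special Lagrangian torus fibration on an open subset of $\cB$ containing $\{|y_l-y_l^0|_\infty<(1-4\sqrt\delta)r_l\text{ for all }l\}$.
\end{prop}

\begin{proof}
Use $\omega_0$ to identify the universal cover of $\cB$ with a convex subset of $\C^d$. Choose the phase of $\Omega_0$ so that it calibrates the tori $\{y=a\}$. Scale $\Omega$ to have the same period on them, so that $\Omega=(1+o(1))\Omega_0$. Let $(\omega_s,\lambda_s,\Omega_s)$, for $0\leq s\leq1$, be the linear interpolation from $(\omega_0,\lambda_0,\Omega_0)$ to $(\omega,\lambda,\Omega)$. Each $(\omega_s,\lambda_s)$ satisfies (\ref{two}).

A \emph{solution} for $(s,a)$ is an embedded torus $T\subset\cB$ with the following properties. The inclusion is a homotopy equivalence, $\omega_s$ and $\operatorname{Im}\Omega_s$ vanish on $T$, and $\lambda_s$ has the same periods on $T$ as $\lambda_0$ has on $\{y=a\}$. We let $a$ range over the box $|a_l-y_l^0|_\infty<(1-\sqrt\delta)r_l$.

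\emph{Step 1: confinement.} The tangent planes of a solution are $C\delta$-close to special Lagrangian planes of $\C^d$. So its volume is at most $1+C\delta$ times that of a flat torus, and its lift $S$ is $C\delta$-calibrated.

Let $q\in T$, and let $\gamma$ be a basis vector of level $l$, whose circle has length $\ell$. At scale $\ell$ about $q$, Lemma \ref{flat} shows that $S$ is close to a plane $P$. Since $S$ is periodic, we may take $P$ to contain the direction $\gamma$. Divide by the translation $\gamma$, and slice by the projection to $P\cap\gamma^\perp$. The coarea formula gives a $1$-cycle in $T$ of class $\gamma$ and length at most $C\ell$, within distance $C\ell$ of $\gamma_q$. By convexity, it and $\gamma_q$ bound a chain in $\cB$ of area at most $C\ell^2\leq C\eps_l/R^2$.

By Stokes' theorem and (\ref{two}), the periods of $\lambda_0$ along $\gamma$ on the flat tori $\{y=y(q)\}$ and $\{y=a\}$ differ by at most $2\delta\eps_lr_l/R$, for large $i$. The blocks beyond $l$ contribute only $O(\eps_{l+1}/R)$ to this difference. The $l$-th blocks of the vectors of level $l$ span $\R^{p_l}$. Hence
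\begin{equation}\label{confined}
|y_l-a_l|\leq C\delta r_l\quad\text{on }T,\quad\text{for every }l,
\end{equation}
where $C$ depends only on $y^0$.

\emph{Step 2: existence.} Now fix $i$. By McLean's theorem, in its version for K\"ahler metrics that need not be Ricci-flat \cite{McL}\cite{Joy}, each solution extends uniquely and smoothly to nearby $(s,a)$. The cohomological obstructions vanish, since $\omega_s$ is exact and $\Omega_s$ has real period.

By (\ref{confined}) the solutions stay in a compact subset of $\cB$. They are minimal for a smooth family of metrics conformal to those of $\omega_s$. By Lemma \ref{flat} their volume ratios are close to $1$ at every scale. So Allard's theorem gives smooth compactness, with embedded limits. The space of solutions is therefore a covering of the simply connected space of parameters $(s,a)$. Let $T_{s,a}$ be the sheet with $T_{0,a}=\{y=a\}$.

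\emph{Step 3: the tori form a fibration.} Contracting $\omega_s$ with the variations of $T_{s,a}$ in $a$ gives closed $1$-forms that span $H^1(T_{s,a},\R)$. They are coclosed with respect to the weight $|\Omega_s|_{\omega_s}$ \cite{Joy}. After a linear change of basis, their primitives on $S$ form a map $v$ with $v-\vartheta$ periodic. Lemma \ref{harmonic} shows that these forms are pointwise independent. So for each $s$, the evaluation map $\bigsqcup_aT_{s,a}\to\cB$ is a local diffeomorphism.

By (\ref{confined}) it is proper, jointly in $s$, over the region $|y_l-y_l^0|_\infty<(1-2\sqrt\delta)r_l$. Thus it is a covering of this region, with one sheet as for $s=0$. The tori $T_{1,a}$ with $|a_l-y_l^0|_\infty<(1-3\sqrt\delta)r_l$ lie in the region, and give the required fibration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose the theorem fails for some $\delta_*>0$, along a sequence $(t_i,\alpha_i)$ with $t_i\to0$. Cover all but an arbitrarily small part of $Sk(X)$ by finitely many generic boxes with disjoint closures. It suffices to fibre almost all the volume over one such box $Q$.

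By Theorem \ref{structurethm}, for almost every $y_1$, then almost every $y_2$, and so on, the point $y$ is regular. At each regular point choose $\delta$ small enough for Proposition \ref{fibration}, and with $\sqrt\delta\ll\delta_*$. Lemma \ref{period} then specifies the admissible radii, in the order $r_k,\ldots,r_1$.

Apply Vitali's covering theorem in this same order. For fixed $y_{<k}$, choose finitely many disjoint admissible cubes covering almost all of $Q_k$. They all remain admissible for every sufficiently small $r_{k-1}$. So for fixed $y_{<k-1}$ we can choose finitely many disjoint cubes covering almost all of $Q_{k-1}$, each carrying such a family. Continuing down to $y_1$, we obtain finitely many disjoint regions $\cB$ that cover as large a fraction of $Q$ as we wish.

For large $i$, Proposition \ref{fibration} applies to all of these regions at once. The union of the fibrations covers at least the fraction $1-\delta_*$ of $X_{t_i}$, which is a contradiction.
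\end{proof}

\begin{rmk}
All the fibres are homologous to vanishing tori of the degeneration. These span the lowest weight space of the limiting mixed Hodge structure, which has dimension one. So the fibres can be oriented to have a common phase.
\end{rmk}

\end{document}
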